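\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\negl}{O(N^{-\infty})}

\begin{document}
\title[Scarring on symplectic submanifolds]
{Scarring on symplectic submanifolds for quantized Anosov maps}
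\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eigenstates of a quantized diagonalizable hyperbolic toral automorphism can concentrate on an invariant subtorus only if it is co-isotropic. We show that this restriction disappears for nonlinear maps. For every $d\geq2$ we construct a smooth symplectic Anosov map of $\bbT^{2d}$ with eigenstates converging to the area measure of a two dimensional symplectic subtorus. We also show that arbitrarily small smooth perturbations of suitable automorphisms create scars on symplectic subtori of dimension larger than $d$, the threshold set by the entropy bound. In both cases the propagator has simple spectrum.
\end{abstract}

\maketitle

\section{Introduction}
How small a set can carry the eigenstates of a chaotic system in the semiclassical limit? By quantum ergodicity, most eigenstates equidistribute (see \cite{BD} for maps of the torus). Rudnick and Sarnak \cite{RS} conjectured that on a compact negatively curved manifold all of them do, so that in particular none concentrate on a totally geodesic submanifold.

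The main general constraint on a limiting measure $\mu$ of an Anosov system is a lower bound for its entropy. Anantharaman and Nonnenmacher \cite{AN} proved such a bound and conjectured that its optimal form is
\begin{equation}\label{eHALF}
h(\mu)\geq\frac12\int\log J^u\,d\mu,
\end{equation}
where $J^u$ is the unstable Jacobian. See \cite{N} for Anosov maps.

For linear maps of the torus, exceptional eigenstates do exist. Faure, Nonnenmacher and De Bi\`evre \cite{FND} found states on $\bbT^2$ with half of their mass on a periodic orbit. In higher dimensions Kelmer \cite{K1} found states concentrating entirely on a co-isotropic subtorus. He then showed that these scars survive certain nonlinear perturbations \cite{K2}, even ones with simple spectrum \cite{K3}.

Co-isotropy is the condition suggested by the uncertainty principle, since it says that the functions defining the subtorus commute. For linear maps it is also necessary. Kim \cite[Theorem 1.3]{Kim}, building on work of Dyatlov and J\'ez\'equel \cite{DJ}, proved that if $A\in\Sp(2d,\bbZ)$ is hyperbolic and diagonalizable, then no limiting measure is supported on an invariant subtorus that is not co-isotropic. This obstruction is not implied by the entropy bound. (Kim also gave an example supported on the union of two transversal symplectic subtori of $\bbT^4$.)

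In this paper we show that nonlinear Anosov maps are subject to no such obstruction. A perturbation can create scars that the linear map cannot have. These scars lie on a single symplectic submanifold, whose codimension may be arbitrarily large.

We use the setup of \cite{K2}. Let $A\in\Sp(2d,\bbZ)$ be hyperbolic, let $\phi_H$ be the time one map of a real Hamiltonian $H\in C^\infty(\bbT^{2d})$, and let $\Phi=A\circ\phi_H$. The quantization of $\Phi$ is the sequence of unitary operators
\[\calU_N(\Phi)=\calU_N(A)\,e^{-2\pi iN\Op_N(H)}\]
on $\calH_N=L^2((\bbZ/N\bbZ)^d)$. The Hamiltonian does not depend on $N$. A \emph{limiting measure} is a weak$^*$ limit, along some sequence $N\to\infty$, of the Wigner distributions $\calW_N(\psi)(f)=\langle\Op_N(f)\psi,\psi\rangle$ of normalized eigenstates. We write $\bbT^{2d}=(\bbT^2)^d$ as a product of symplectic tori and consider the subtorus
\[X=(\bbT^2)^m\times\{0\},\]
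with its normalized volume measure $\vol_X$.

\begin{thm}\label{tTWO}
Let $d\geq2$ and $X=\bbT^2\times\{0\}\subset\bbT^{2d}$. There are a hyperbolic $A\in\Sp(2d,\bbZ)$ preserving $X$ and a smooth $H$ vanishing near $X$, such that $\Phi=A\circ\phi_H$ is Anosov, $\calU_N(\Phi)$ has simple spectrum for every $N$, and $\vol_X$ is a limiting measure.

Moreover, every measure $\mu=w\,\vol_X+(1-w)\delta_0$, $0\leq w\leq1$, that satisfies \eqref{eHALF} is a limiting measure. This includes one for which \eqref{eHALF} is an equality.
\end{thm}

A co-isotropic submanifold of $\bbT^{2d}$ has dimension at least $d$, whereas these measures live in dimension two for every $d$. The perturbation in Theorem \ref{tTWO} is not small. Our second result shows that the co-isotropy theorem for linear maps already fails after arbitrarily small perturbations, and that dimension takes the place of co-isotropy.

\begin{thm}\label{tSMALL}
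Let $1\leq m\leq d-2$ and $X=(\bbT^2)^m\times\{0\}$. There is a diagonalizable hyperbolic $A\in\Sp(2d,\bbZ)$ preserving $X$, whose expanding eigenvalues all have the same modulus, with the following property.
\begin{enumerate}
\item If $\dim X>d$, then every neighborhood of $0$ in $C^\infty(\bbT^{2d})$ contains an $H$ vanishing near $X$, such that $\calU_N(\Phi)$ has simple spectrum for every $N$ and $\vol_X$ is a limiting measure.
\item If $\dim X<d$, then for every $H$ that is small enough in $C^2$ and whose flow preserves $X$, no limiting measure is supported on $X$.
\end{enumerate}
\end{thm}

Part (2) follows quickly from the known entropy bound. It is included to show that the threshold in part (1) is the right one.

The mechanism is easiest to describe on $\bbT^4=\bbT^2\times\bbT^2$, where the first factor $X$ is the more strongly expanded one. A wave packet in the second factor stays near $0$ for a time of order $\log N$, during which it is stretched, and then leaves along a homoclinic orbit. At the homoclinic point the perturbation exchanges the contents of the two factors. The stretched packet now spreads over $X$. For suitable $N$ the quantum dynamics on $X$ has a very short period, so the packet reassembles, and it does so in the shape it had \emph{before} it was stretched. It is ready for the next exchange in time provided that $X$ carries more than half of the topological entropy. The whole state is then periodic up to $\negl$, and spends only a bounded time in each period away from $X$.

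The short periods are those of \cite{BoD,FND}, and tensor products of time shifted packets appear in Kim's example \cite{Kim}. The new ingredient is the exchange along a homoclinic orbit. We pass from approximate to exact eigenstates by a Baire category argument. Such an argument gives the simple spectrum in \cite{K3}, and quasimodes are turned into eigenstates in \cite{CKS} by changing the quantization. Here the quantization is the standard one.

\begin{rem}
The cotangent bundle of a totally geodesic submanifold is symplectic, so our scars are the analogue for maps of those considered in \cite{RS}. We make no claim about geodesic flows. Unlike the co-isotropic scars of \cite{K2}, ours are constructed only along a geometrically growing sequence of $N$. The case $\dim X=d$ of Theorem \ref{tSMALL} is left open.
\end{rem}

\section{Background: Quantum maps and wave packets}\label{sQUANT}
We recall the facts we need, referring to \cite{BD,DJ,K2} for the torus and to \cite{Zw} for the Weyl calculus. We write $e(t)=e^{2\pi it}$, and $u\doteq v$ when $u$ and $v$ agree up to a constant factor of modulus one.

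\subsection{Classical dynamics}
Points of $\bbT^{2d}$ are written $x=(x_1,\ldots,x_d)$ with $x_i=(p_i,q_i)\in\bbT^2$. We call the $d$ factors \emph{slots}. Slots $1,\ldots,m$ are \emph{tangential}, and the other $r=d-m$ slots are \emph{normal}. The flow $\phi^t_H$ is given by $\dot q=\partial_pH$, $\dot p=-\partial_qH$.

An orthogonal $d\times d$ matrix acts symplectically on $\bbR^{2d}$, by acting on both $p$ and $q$. If $J$ is antisymmetric, the flow of the quadratic form $p\cdot Jq$ is $e^{tJ}$. In a single slot we use the symmetric matrix
\[B=\begin{pmatrix}5&2\\2&1\end{pmatrix},\quad\text{with eigenvalues }\lambda^{\pm1},\quad\lambda=3+2\sqrt2.\]

\subsection{Quantum mechanics on the torus}
The inner product on $\calH_N$ is taken with respect to the uniform probability measure, and $\calH_N$ is the tensor product of the spaces of the slots. For $n=(n_1,n_2)\in\bbZ^{2d}$ let $e_n(x)=e(n_1\cdot p+n_2\cdot q)$ and
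\begin{equation}\label{eOP}
\Op_N(e_n)\psi(j)=e\Big(\frac{n_1\cdot n_2}{2N}\Big)e\Big(\frac{n_2\cdot j}{N}\Big)\psi(j+n_1).
\end{equation}
For smooth $f$, the operator $\Op_N(f)$ is defined by Fourier expansion. The unitary operators \eqref{eOP} depend only on $n$ modulo $2N$. Those with $n\in[0,N)^{2d}$ form an orthogonal basis of the space of operators on $\calH_N$.

Let $\Op$ be the Weyl quantization on $\bbR^d$ with $\hbar=1/(2\pi N)$. The operator $\Op(e_n)$ is a phase space translation by a vector of length $|n|/N$. For a Schwartz function $g$ define $\Pi g\in\calH_N$ by
\[\Pi g(j)=\sum_{\omega\in\bbZ^d}g(j/N+\omega).\]
Then $\Op_N(f)\Pi=\Pi\Op(f)$ for periodic $f$. Translating $g$ in phase space by an integer vector changes $\Pi g$ only by a phase.

All integer symplectic matrices $M$ in this paper are products of powers of $B$ in single slots and signed permutations of slots. They satisfy the parity condition for quantization. Thus there is a unitary $\calU_N(M)$, unique up to a phase, with
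\[\calU_N(M)^*\Op_N(f)\calU_N(M)=\Op_N(f\circ M).\]
It satisfies $\calU_N(M)\Pi\doteq\Pi\widehat M$, where $\widehat M$ is the metaplectic operator of $M$. Finally, $\calU_N(\phi_H)=e^{-2\pi iN\Op_N(H)}$.

The following observation is well known \cite{BoD,FND}.

\begin{lem}\label{lPER}
For an integer $T\geq1$, the number $N=\frac{\lambda^T-\lambda^{-T}}{\lambda-\lambda^{-1}}$ is an integer, and $\calU_N(B)^{2T}$ is a scalar.
\end{lem}
\begin{proof}
These numbers satisfy $N_{T+1}=6N_T-N_{T-1}$ with $N_0=0$, $N_1=1$. Testing on eigenvectors gives $B^T-B^{-T}=N(B-B^{-1})$. Since $B\equiv B^{-1}\pmod2$, we get $B^{2T}\equiv I\pmod{2N}$. Hence $\calU_N(B)^{2T}$ commutes with every $\Op_N(e_n)$.
\end{proof}

\subsection{Wave packets}
Let $I$ be a set of slots and let $x_I$ denote the corresponding variables. For $z\in\bbR^{2|I|}$ and $M\in\Sp(2|I|,\bbR)$, let $g_{z,M}$ be the normalized Gaussian on $\bbR^{|I|}$ whose Wigner function is
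\begin{equation}\label{eWIG}
(\pi\hbar)^{-|I|}\exp\big(-|M^{-1}(x_I-z)|^2/\hbar\big).
\end{equation}
It is defined up to a phase. The quantization of an affine symplectic map $F$ takes $g_{z,M}$ to $g_{F(z),(DF)M}$. We allow $z$ and $M$ to depend on $N$, and call $g_{z,M}$ a \emph{packet} with center $z$ if
\begin{equation}\label{ePACK}
z=O(1),\qquad\sqrt\hbar\,\norm{M}=O(1/\log N).
\end{equation}
We use the same word for $\Pi g_{z,M}$, whose center is a point of the torus.

The next lemma says that a packet only feels the Hamiltonian near its center. Its proof is standard and is given in Appendix \ref{sAPP}.

\begin{lem}\label{lLOC}
Let $g$ be a packet in the slots $I$ with center $z$, let $\Psi'$ be a vector of bounded norm in the other slots, and let $\epsilon>0$.
\begin{enumerate}
\item If $f\in C^\infty(\bbT^{2d})$ vanishes whenever $x_I$ is within $\epsilon$ of $z$, then
\[\Op_N(f)(\Pi g\otimes\Psi')=\negl.\]
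\item Let $Q$ be a real polynomial of degree at most two on $\bbR^{2|I|}$. If $H(x)=Q(x_I)$ whenever $x_I$ is within $\epsilon$ of the arc $\set{\phi_Q^t(z):0\leq t\leq1}$, then
\[\calU_N(\phi_H)(\Pi g\otimes\Psi')=\Pi\big(e^{-i\Op(Q)/\hbar}g\big)\otimes\Psi'+\negl.\]
\end{enumerate}
The constants depend only on $f,H,Q,\epsilon$ and on the bounds for $\Psi'$ and in \eqref{ePACK}.
\end{lem}

\subsection{The entropy bound}
For Theorem \ref{tSMALL}(2) we use the main theorem of \cite[\S1.3]{N}. If $\Phi$ is Anosov, then every limiting measure of $\calU_N(\Phi)$ satisfies
\begin{equation}\label{eENT}
h(\mu)\geq\int\log J^u\,d\mu-\frac d2\,\lambda_{\max},
\end{equation}
where $\lambda_{\max}=\lim_{t\to\infty}\frac1t\log\sup_x\norm{D\Phi^t(x)}$.

\section{Dynamics near a symplectic subtorus}\label{sCLAS}
We carry out two constructions in parallel. Case I leads to Theorem \ref{tTWO}, and Case II to Theorem \ref{tSMALL}.

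\subsection{The exchange}
Let $\xi=(\frac12,\frac12)$, and let $Z\subset\bbT^2$ be the union of the closed discs of radius $\frac1{10}$ about $0$ and $\xi$. In each case we define a signed permutation $\gamma$ of the slots, a Hamiltonian $H_0$ that performs $\gamma$ locally in $\nu$ steps, and a number $\delta\leq\frac1{100}$.

\medskip\noindent\emph{Case I.} Here $\nu=1$. Let $\gamma$ act on the slots $m,d$ by $(x_m,x_d)\mapsto(x_d,-x_m)$. Write $\gamma=e^J$ with $J$ antisymmetric, and let $Q=p\cdot Jq$, a quadratic form on $\bbR^4$. Fix a smooth $\kappa_0:\bbR\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For a small absolute constant $\epsilon_0$, chosen in Proposition \ref{pANOS}, put $\kappa(t)=\kappa_0(\epsilon_0\log(10t))$ and
\[H_0(x)=\kappa(|x'|)\,Q(x'),\qquad x'=(x_m-\xi,\,x_d-\xi),\]
extended periodically. Let $\delta=e^{-1/\epsilon_0}/40$, so that $H_0=Q(x')$ for $|x'|\leq4\delta$.

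\medskip\noindent\emph{Case II.} Here $r\geq2$, $\nu$ is any large integer, and $\delta=\frac1{100}$. Let $\gamma$ be the permutation that moves the contents of three slots according to $m\to d-1\to d\to m$. It is a rotation of $\bbR^3$ about the diagonal, so $\gamma=e^J$ with $J$ antisymmetric and $J(1,1,1)^t=0$. The form $Q=p\cdot Jq$ on $\bbR^6$ then depends only on $x_m-x_d$ and $x_{d-1}-x_d$. Let $\chi\in C_c^\infty(\bbR^2)$ be supported in the disc of radius $\frac1{10}$ and equal to $1$ on the disc of radius $\frac1{20}$. Put
\[H_0(x)=\frac1\nu\,\chi(x_d-\xi)\,\chi(x_m-x_d)\,\chi(x_{d-1}-x_d)\,Q(x_m,x_{d-1},x_d),\]
extended periodically. Note that $H_0\to0$ in $C^\infty$ as $\nu\to\infty$.

\medskip
In both cases we work with the closed affine space of real Hamiltonians
\[\calK=\set{H\in C^\infty(\bbT^{2d}):H(x)=H_0(x)\text{ whenever }x_d\in Z}.\]
Every $H\in\calK$ vanishes when $\dist(x_d,0)\leq\frac1{10}$, and in particular near $X$.

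\subsection{The linear map}
The homoclinic points of $B$ are dense in $\bbT^2$. Fix one, $z_0$, with $\dist(z_0,\xi)<\delta$. Since $\dist(B^sz_0,0)=O(\lambda^{-|s|})$, we can fix an even integer $l>0$ such that
\begin{equation}\label{eHOM}
\sum_{t\in\bbZ\setminus\{0\}}\dist(B^{lt}z_0,0)<\delta.
\end{equation}
Let $k$ be a positive even integer, with $k=l$ in Case II. Let $D$ act by $B^k$ in each tangential slot and by $B^l$ in each normal slot.

Let $C$ be the cyclic shift that moves the content of slot $i$ to slot $i+1$ modulo $d$, and put $S=C\gamma^{-1}$. Then $S$ permutes the tangential slots cyclically. In Case I it also permutes the normal slots cyclically, with one change of sign. In Case II it permutes the slots $m+1,\ldots,d-1$ cyclically and fixes slot $d$. In particular $S$ commutes with $D$. We define
\[A=DS.\]
This matrix is hyperbolic and diagonalizable, preserves $X$, and does not depend on $\nu$. For example, in Case I with $d=2$ it is $B^k\oplus(-B^l)$. If $L$ denotes the order of $S$, then
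\begin{equation}\label{eSHIFT}
A^\tau\gamma=D^\tau C\qquad\text{for }\tau\equiv1\pmod L.
\end{equation}

\subsection{Hyperbolicity}
\begin{prop}\label{pANOS}
Suppose that $\epsilon_0$ is small (Case I) or that $\nu$ is large (Case II), independently of $k$ and $l$. Then $A\circ\phi_H$ is Anosov for all $H$ sufficiently $C^2$-close to $H_0$.
\end{prop}
\begin{proof}
In Case I we have $|t\kappa'(t)|+|t^2\kappa''(t)|=O(\epsilon_0)$. Hence the Hessian of $H$ is $\kappa(|x'|)$ times that of $Q$, up to an error $O(\epsilon_0)$. Along any orbit the variational equation therefore has the form $\dot Y=(a(t)J+O(\epsilon_0))Y$ with $0\leq a\leq1$. In Case II the same holds with $a=0$ once $\nu\geq1/\epsilon_0$. By Gronwall's inequality,
\[D\phi_H(x)=e^{\theta(x)J}+O(\epsilon_0)\]
for some real $\theta(x)$.

The unstable and stable spaces $E^u,E^s$ of $A$ are the sums over all slots of the two eigenlines of $B$. They are orthogonal, and $e^{\theta J}$ acts isometrically on each. The map $A$ expands $E^u$ and contracts $E^s$ by a factor of at least $\lambda>5$. So for small $\epsilon_0$, the derivative of $A\circ\phi_H$ maps the cone $\set{|v_s|\leq|v_u|}$ strictly into itself and at least doubles the lengths of its vectors. Its inverse does the same to the cone $\set{|v_u|\leq|v_s|}$. This is the cone criterion for an Anosov map.
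\end{proof}

\section{Scarring on symplectic subtori}\label{sSCAR}
In Sections \ref{sSTATE}--\ref{sEIG} we assume that
\begin{equation}\label{eMORE}
mk>rl.
\end{equation}
This says that $X$ carries more than half of the topological entropy of $A$. We fix a real number $\beta$ with
\[\frac{rl}2\leq\beta<\frac{mk+rl}4,\]
taking $\beta=rl/2$ unless $m=1$. The measure we aim for is
\begin{equation}\label{eMU}
\mu=w\,\vol_X+(1-w)\delta_0,\qquad w=\frac{mk+rl-2\beta}{mk}.
\end{equation}
In particular $\mu=\vol_X$ when $\beta=rl/2$.

Let $\tau\to\infty$ through the integers congruent to $1$ modulo $L$, and set
\[T=\frac{(mk+rl)\tau}2,\qquad c=\frac{rl\tau}2,\qquad b=\beta\tau,\qquad N=\frac{\lambda^T-\lambda^{-T}}{\lambda-\lambda^{-1}}.\]
Then $T$ and $c$ are integers, $c\leq b<T/2$, $N\asymp\lambda^T$ and $\tau\asymp\log N$. All other parameters, including $\nu$, remain fixed.

\subsection{The state of one slot}\label{sSTATE}
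Let $\calA=\set{-c,c}$ in Case I and $\calA=\set{-c,\,c-l\tau,\,c}$ in Case II. Put
\[\calB=\calA+\set{0,lL,\ldots,(\nu-1)lL},\qquad y=\sum_{a\in\calB}B^{-a}z_0\in\bbT^2.\]
We have $\calB\subset-c+l\bbZ$. So by \eqref{eHOM}, for $s\in-c+l\bbZ$,
\begin{equation}\label{eITIN}
\dist(B^sy,0)<\delta\ \text{ if }s\notin\calB,\qquad\dist(B^sy,\xi)<2\delta\ \text{ if }s\in\calB.
\end{equation}

Let $\rho=\lambda^{-b}/\tau$ and $\rho'=\hbar/\rho$. The upper bound on $\beta$ gives $\rho'\leq\rho$ for large $\tau$. Let $M_0=\hbar^{-1/2}\operatorname{diag}(\rho',\rho)$ in the coordinates $(p,q)$, and define
\[\psi(s)=\calU_N(B)^s\,\Pi g_{y,M_0},\qquad s\in\bbZ.\]
We call $s$ the \emph{age} of this state. By Lemma \ref{lPER},
\begin{equation}\label{eREV}
\psi(s+2T)\doteq\psi(s).
\end{equation}
Also $\sqrt\hbar\norm{B^sM_0}\leq\lambda^{|s|}\rho$. Hence $\psi(s)$ is a packet with center $B^sy$ whenever $|s|\leq b+O(1)$.

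\begin{lem}\label{lONE}
We have $\norm{\psi(0)}\to1$. For fixed $n\in\bbZ^2\setminus\{0\}$, uniformly in $s$,
\[\calW_N(\psi(s))(e_n)\longrightarrow
\begin{cases}
1&\text{if }|s|\leq b\text{ and }\dist(s,\calA)\geq\sqrt\tau,\\
0&\text{if }b+\sqrt\tau\leq|s|\leq T-\sqrt\tau.
\end{cases}\]
\end{lem}
\begin{proof}
Write $g=g_{y,M_0}$. For any $n\in\bbZ^2$, Poisson summation gives
\[\langle\Op_N(e_n)\Pi g,\Pi g\rangle=\sum_{\omega\in\bbZ^2}c_\omega\langle\Op(e_{n+N\omega})g,g\rangle_{L^2(\bbR)},\]
with $|c_\omega|=1$ and $c_0=1$. By \eqref{eWIG},
\begin{equation}\label{eCHAR}
\langle\Op(e_n)g,g\rangle=e_n(y)\exp\big(-\pi^2(\rho'^2n_1^2+\rho^2n_2^2)\big).
\end{equation}
Suppose that $|n|\leq N/2$. Since $N\rho'=1/(2\pi\rho)$, a term with $\omega\neq0$ is at most $\exp(-|\omega|^2/(16\rho^2))$ in modulus. So $\calW_N(\psi(0))(e_n)$ equals \eqref{eCHAR} up to $o(1)$, uniformly in such $n$. The case $n=0$ is the first claim.

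For fixed $n\neq0$ we have $\calW_N(\psi(s))(e_n)=\calW_N(\psi(0))(e_{nB^s})$, and $|nB^s|\leq N/2$ in both ranges of $s$. In the first range $\rho|nB^s|=O(1/\tau)$ and $e_{nB^s}(y)=e_n(B^sy)\to1$. In the second range the second coordinate of $nB^s$ has size $\asymp\lambda^{|s|}$, because the eigenlines of $B$ have irrational slopes. As $\rho\lambda^{|s|}\geq\lambda^{\sqrt\tau}/\tau\to\infty$, the limit is $0$.
\end{proof}

\subsection{A periodic state}
Let $\Psi_0=\psi(s_1)\otimes\cdots\otimes\psi(s_d)$, with the ages
\[s_i=c+ik\tau\quad(1\leq i<m),\qquad s_{m+i}=-c+il\tau\quad(0\leq i\leq r).\]
Thus $s_d=c$, and $s_m=-c\equiv c+mk\tau\pmod{2T}$. Define
\[\Psi_t=\calU_N(A)^t\,\calU_N(\gamma)\Psi_0,\qquad1\leq t\leq\tau.\]
The matrix $D^\tau C$ moves each factor to the next slot. It then adds $k\tau$ to its age if the new slot is tangential, and $l\tau$ if it is normal. This reproduces the list of ages modulo $2T$. By \eqref{eSHIFT} and \eqref{eREV},
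\begin{equation}\label{eCLOSE}
\Psi_\tau\doteq\Psi_0.
\end{equation}

Each $\Psi_t$ is a product state. Up to phases, order and the reflection $\calU_N(-I)$, its factors are
\begin{equation}\label{eAGES}
\begin{aligned}
&\psi(c+ik\tau+kt),&&0\leq i<m,&&\text{in the tangential slots,}\\
&\psi(-c+il\tau+lt),&&0\leq i<r,&&\text{in the normal slots.}
\end{aligned}
\end{equation}
Put $t_0=(\nu-1)L+1$. For $t_0\leq t<\tau$ the normal ages lie in $[-c,c]$ and not in $\calB$. So by \eqref{eITIN},
\begin{equation}\label{eIDLE}
\begin{gathered}
\text{for $t_0\leq t<\tau$, the factor of $\Psi_t$ in slot $d$ is a packet}\\
\text{with center within $\delta$ of $0$.}
\end{gathered}
\end{equation}

We now show that the nonlinear propagator follows this sequence of states.

\begin{prop}\label{pPROP}
Let $H\in\calK$ and $U=\calU_N(A\circ\phi_H)$. Then $\Op_N(H)\Psi_t=\negl$ for $t_0\leq t<\tau$, and
\[U^t\Psi_0\doteq\Psi_t+\negl\qquad\text{for }t_0\leq t\leq\tau.\]
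Both estimates are uniform in $t$.
\end{prop}
\begin{proof}
The first claim follows from \eqref{eIDLE} and Lemma \ref{lLOC}(1) with $I=\{d\}$. It implies that $U\Psi_t=\Psi_{t+1}+\negl$ for $t_0\leq t<\tau$. Since $\tau=O(\log N)$, it remains to prove the second claim for $t=t_0$.

Let $I$ be the set of slots moved by $\gamma$. Their ages in $\Psi_0$ are the elements of $\calA$. Hence $\Psi_0\doteq\Pi g\otimes\Psi'$ with $g$ a packet in the slots $I$.

\emph{Case I.} Here $t_0=1$. By \eqref{eITIN} we can take the center of $g$ in the ball $|x'|<3\delta$. The flow of $Q(x')$ preserves this ball, and $H=Q(x')$ for $|x'|\leq4\delta$, so Lemma \ref{lLOC}(2) applies. The time one map of this flow is $(x_m,x_d)\mapsto(x_d,2\xi-x_m)$, which is $\gamma$ followed by an integer translation. Therefore $\calU_N(\phi_H)\Psi_0\doteq\calU_N(\gamma)\Psi_0+\negl$, as required.

\emph{Case II.} The elements of $\calA$ are at least $l\tau$ apart. So for $0\leq t<t_0$ and each $a\in\calA$,
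\[B^{a+lt}y=y_t+o(1),\qquad y_t=\sum_{i=0}^{\nu-1}B^{l(t-iL)}z_0.\]
In particular we can take the center of $g$ within $o(1)$ of the diagonal $\set{x_m=x_{d-1}=x_d}\subset\bbR^6$. The rotations $R_\theta=e^{\theta J}$ fix this diagonal pointwise, and they commute with $B^l$ acting on all three slots. We show by induction that for $0\leq t\leq t_0$,
\begin{equation}\label{eIND}
U^t\Psi_0\doteq\calU_N(A)^t\big(\Pi\widehat R_\theta g\otimes\Psi'\big)+\negl,\qquad\theta=\frac{\lceil t/L\rceil}{\nu}.
\end{equation}
This is clear for $t=0$. Suppose it holds for some $t<t_0$. The main term is then a packet in three slots, one of which is slot $d$, tensored with a vector in the other slots. All three coordinates of its center are $y_t+o(1)$.

If $L\nmid t$, then $y_t$ is within $\delta$ of $0$ by \eqref{eHOM}. So $\calU_N(\phi_H)$ fixes the state up to $\negl$, and $\theta$ does not change. If $L\mid t$, then $A^t$ acts by $B^{lt}$ in every slot, so the packet occupies the slots $I$, and $y_t$ is within $2\delta$ of $\xi$. Hence $H=Q/\nu$ in a fixed neighborhood of the center, which the flow of $Q/\nu$ moves only by $o(1)$. By Lemma \ref{lLOC}(2), $\calU_N(\phi_H)$ increases $\theta$ by $1/\nu$. This proves \eqref{eIND}. At $t=t_0$ we have $\theta=1$ and $R_1=\gamma$.
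\end{proof}

Next we find the distribution of any superposition of the $\Psi_t$ with equal weights.

\begin{prop}\label{pAVR}
Fix $n\in\bbZ^{2d}$.
\begin{enumerate}
\item Uniformly for distinct $t,t'\in[t_0,\tau]$, we have $\langle\Op_N(e_n)\Psi_t,\Psi_{t'}\rangle=\negl$.
\item If $v=\tau^{-1/2}\sum_{t=t_0}^\tau a_t\Psi_t$ with $|a_t|=1$, then $\calW_N(v)(e_n)\to\mu(e_n)$, uniformly in the $a_t$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By symmetry we may assume that $t<t'$. Applying $\calU_N(A)^{\tau-t'}$ gives
\[\langle\Op_N(e_n)\Psi_t,\Psi_{t'}\rangle=\langle\Op_N(e_n\circ A^{t'-\tau})\Psi_{t''},\Psi_\tau\rangle,\]
with $t''=t+\tau-t'\in[t_0,\tau)$. This is a product of $d$ bounded factors, one for each slot. In slot $d$ the frequency of $e_n\circ A^{t'-\tau}$ is $O(\lambda^{l\tau})$. The corresponding operator translates a packet by $O(\lambda^{l\tau-T})$, which is $o(1)$ by \eqref{eMORE}.

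By \eqref{eIDLE}, \eqref{eCLOSE} and \eqref{eITIN}, the factor from slot $d$ is thus the inner product of a packet centered within $2\delta$ of $0$ and a packet centered within $2\delta$ of $\xi$. Take a real $f\in C^\infty(\bbT^2)$ equal to $1$ on the first disc of $Z$ and to $0$ on the second. Lemma \ref{lLOC}(1), applied to $1-f$ and to $f$, shows that this inner product is $\negl$.

(2) By (1) it suffices to find the limit of $\tau^{-1}\sum_t\calW_N(\Psi_t)(e_n)$. We apply Lemma \ref{lONE} and \eqref{eREV} to the factors \eqref{eAGES}. After discarding $O(\sqrt\tau)$ values of $t$, each factor converges uniformly to Lebesgue measure if its age is at distance more than $b$ from $2T\bbZ$, and to $\delta_0$ otherwise.

The normal ages lie in $[-c,c]$, so the normal factors converge to $\delta_0$. The tangential ages lie in $[c,2T-c]$. If $b=c$, all tangential factors converge to Lebesgue measure and the limit is $\vol_X$. If $m=1$, the single tangential age $c+kt$ lies in $(b,2T-b)$ for a proportion $(2T-2b)/(k\tau)+o(1)=w+o(1)$ of the values of $t$. In either case the limit is \eqref{eMU}.
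\end{proof}

\subsection{From periodic states to eigenstates}\label{sEIG}
Propositions \ref{pPROP} and \ref{pAVR} already give, for every $H\in\calK$, quasimodes with error $\negl$ that converge to $\mu$. To obtain eigenstates we must separate their eigenvalue from the rest of the spectrum without leaving $\calK$. For this we use the familiar redundancy of Weyl symbols on the torus under translation by half periods \cite{HB}.

\begin{lem}\label{lSYM}
For every $N\geq1$ and every Hermitian operator $E$ on $\calH_N$ there is a real $G\in C^\infty(\bbT^{2d})$, vanishing whenever $x_d\in Z$, such that $\Op_N(G)=E$ and
\[\norm{G}_{C^i}\leq C_iN^{2d+i}\norm{E}\qquad\text{for all }i\geq0.\]
\end{lem}
\begin{proof}
Let $\Lambda=(\frac1{2N}\bbZ/\bbZ)^{2d}$. Since \eqref{eOP} depends only on $n$ modulo $2N$, for any smooth $G$ we have
\[\Op_N(G)=\sum_{x\in\Lambda}G(x)\Delta_x,\qquad\Delta_x=(2N)^{-2d}\sum_{n\bmod2N}e_{-n}(x)\Op_N(e_n).\]
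For $x$ with coordinates $(p,q)=\frac1{2N}(a,a')$, summing over $n_2$ gives
\[\Delta_x\psi(j)=(2N)^{-d}\,e\Big(\frac{a\cdot(2j-a')}{2N}\Big)\psi(a'-j).\]
So adding $\frac12$ to a coordinate of $x$ changes $\Delta_x$ at most by a sign.

Expand $E$ in the orthogonal basis $\Op_N(e_n)$ and take the real part of the resulting trigonometric polynomial. This gives $E=\sum_xc_x\Delta_x$ with real coefficients satisfying $|c_x|\leq N^{2d}\norm{E}$. If $x_d$ is within $\frac18$ of $\{0,\xi\}$, then $x_d+(\frac12,0)$ is not, and we transfer $c_x$ to the translated point with the appropriate sign. After this $|c_x|\leq2N^{2d}\norm{E}$, and $c_x=0$ whenever $x_d$ is within $\frac18$ of $\{0,\xi\}$. Let $G$ be the sum of rescaled copies of a fixed bump function, of radius $1/(100N)$, centered at the points $x\in\Lambda$ and taking the values $c_x$ there.
\end{proof}

For $j\geq1$, let $\calO_j$ be the set of $H\in\calK$ with the following property: for some $N\geq j$, the operator $\calU_N(A\circ\phi_H)$ has a simple eigenvalue whose normalized eigenstate $\psi$ satisfies
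\[|\calW_N(\psi)(e_n)-\mu(e_n)|<1/j\qquad\text{for all }|n|\leq j.\]

\begin{prop}\label{pDENSE}
Each $\calO_j$ is open and dense in $\calK$.
\end{prop}
\begin{proof}
Openness follows from the continuity of the spectral projection of a simple eigenvalue. For density, fix $H\in\calK$ and $i\geq0$. We find elements $H+G\in\calO_j$ with $\norm{G}_{C^i}\to0$ as $\tau\to\infty$.

Let $U=\calU_N(A\circ\phi_H)$ and $u=\Psi_{t_0}/\norm{\Psi_{t_0}}$, and note that $\norm{\Psi_{t_0}}\to1$. By Proposition \ref{pPROP} and \eqref{eCLOSE} there is a real $\alpha=\alpha(N)$ such that
\[U^\tau u=e(\alpha)u+\negl,\qquad\Op_N(H)u=\negl.\]
Moreover $\langle U^tu,u\rangle=\negl$ for $0<t<\tau$. For $t\leq\tau/2$ this follows from Propositions \ref{pPROP} and \ref{pAVR}(1). The other values of $t$ reduce to these, since $\langle U^tu,u\rangle=\langle U^\tau u,U^{\tau-t}u\rangle$.

Let $K=2d+i$. As $\eta$ runs over $[0,N^{-K}]$, the point $\zeta=e((\alpha-\eta)/\tau)$ covers an arc of length $2\pi N^{-K}/\tau$. Since $U$ has at most $N^d$ eigenvalues, for large $\tau$ we can choose $\eta$ so that
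\begin{equation}\label{eGAP}
\dist(\zeta,\operatorname{Spec}U)\geq N^{-K-d-1}.
\end{equation}
Let $P$ be the orthogonal projection onto $u$. Lemma \ref{lSYM} gives a $G$ with $N\Op_N(G)=\eta P$, $H+G\in\calK$ and $\norm{G}_{C^i}=O(1/N)$. Since $[\Op_N(H),P]=\negl$, the new propagator is
\[U'=\calU_N(A\circ\phi_{H+G})=Ue^{-2\pi i\eta P}+\negl.\]

Up to $\negl$, the operator $U'$ sends $U^tu$ to $U^{t+1}u$ for $0<t<\tau$, and sends $U^\tau u$ to $e(\alpha-\eta)Uu=\zeta^\tau Uu$. Hence
\[v=\tau^{-1/2}\sum_{t=1}^\tau\zeta^{-t}U^tu\qquad\text{satisfies}\qquad(U'-\zeta)v=\negl.\]
By Proposition \ref{pPROP}, $v$ differs by $o(1)$ from a vector of the form treated in Proposition \ref{pAVR}(2). So $\calW_N(v)(e_n)\to\mu(e_n)$ for every $n$, and in particular $\norm v\to1$.

On the other hand, $Ue^{-2\pi i\eta P}$ agrees with $U$ on the hyperplane $u^\perp$. By \eqref{eGAP}, for large $\tau$,
\[\norm{(U'-\zeta)\varphi}\geq\tfrac12N^{-K-d-1}\norm\varphi\qquad\text{for all }\varphi\in u^\perp.\]
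So the unitary operator $U'$ has at most one eigenvalue, counted with multiplicity, at distance less than $\frac12N^{-K-d-1}$ from $\zeta$. Expanding $v$ in eigenstates of $U'$ shows that there is exactly one, and that $v$ is within $\negl$ of its eigenspace. Thus $H+G\in\calO_j$ for large $\tau$.
\end{proof}

\begin{prop}\label{pGEN}
For a residual set of $H\in\calK$, the measure $\mu$ is a limiting measure and $\calU_N(A\circ\phi_H)$ has simple spectrum for every $N$.
\end{prop}
\begin{proof}
If $H\in\bigcap_j\calO_j$, there are eigenstates whose Wigner distributions converge to $\mu$ on every $e_n$. Since $|\calW_N(\psi)(e_n)|\leq1$, they converge on every smooth function.

Now fix $N$. The discriminant of the characteristic polynomial of $\calU_N(A)e^{-2\pi iE}$ is a real analytic function of the Hermitian operator $E$. It is not identically zero, because every unitary operator has this form. So it is nonzero on an open dense set of $E$. By Lemma \ref{lSYM}, the set of $H\in\calK$ giving simple spectrum for this $N$ is open and dense. Intersect these sets over all $N$.
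\end{proof}

The space $\calK$ is completely metrizable, so by Baire's theorem its residual subsets contain Hamiltonians arbitrarily close to $H_0$ in $C^\infty$.

\subsection{Proof of Theorem \ref{tTWO}}
Use Case I with $m=1$, $r=d-1$ and an even $k>rl$. As $\beta$ runs over its range, the weight $w$ in \eqref{eMU} runs over $(w_0,1]$, where
\[w_0=\frac{k+rl}{2k}<1.\]
The space $\calK$ does not depend on $\beta$. We can therefore choose $H$ satisfying the conclusion of Proposition \ref{pGEN} for all rational $\beta$ at once, and so close to $H_0$ that $\Phi$ is Anosov by Proposition \ref{pANOS}. The set of limiting measures is weak$^*$ closed, so it contains $w\,\vol_X+(1-w)\delta_0$ for all $w\in[w_0,1]$.

Since $\Phi=A$ near $X$, for any $w\in[0,1]$ this measure has entropy $wk\log\lambda$, and the integral of $\log J^u$ against it is $(k+rl)\log\lambda$. So \eqref{eHALF} holds exactly when $w\geq w_0$, with equality at $w_0$. \qed

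\begin{rem}
The same proof shows that $\vol_X$ is a limiting measure in Case I for any $m,r\geq1$, whenever \eqref{eMORE} holds. For $d=2$ the matrix $A=B^k\oplus(-B^l)$ has no nonzero invariant rational isotropic subspace, so it has none of the co-isotropic subtori of \cite{K1,K2}.
\end{rem}

\subsection{Proof of Theorem \ref{tSMALL}}
Let $A$ be the matrix of Case II. Its singular values, and the moduli of its eigenvalues, are $e^{\pm\sigma}$ with $\sigma=l\log\lambda$.

(1) Since $k=l$, the assumption $2m>d$ is the same as \eqref{eMORE}. Given an open neighborhood of $0$ in $C^\infty(\bbT^{2d})$, take $\nu$ so large that it contains $H_0$. By Proposition \ref{pGEN} with $\beta=rl/2$, it contains an $H\in\calK$ with the required properties.

(2) Let $\epsilon=\sigma/(4d)$. If $H$ is small enough in $C^2$, then $\Phi$ is Anosov, $\norm{D\Phi^{\pm1}}\leq e^{\sigma+\epsilon}$, and $\log J^u\geq d(\sigma-\epsilon)$. By \eqref{eENT}, every limiting measure $\mu$ satisfies
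\[2h(\mu)\geq d(\sigma-3\epsilon).\]
Suppose that $\mu$ is supported on $X$, where $\dim X\leq d-1$. Ruelle's inequality \cite{Ru} bounds $h(\mu)$ by the integrated sum of the positive Lyapunov exponents of $\Phi|_X$, and also by that of $\Phi^{-1}|_X$. Adding these two bounds gives
\[2h(\mu)\leq(d-1)(\sigma+\epsilon).\]
Together the two inequalities give $\sigma\leq(4d-1)\epsilon$, a contradiction. \qed

\appendix
\section{Proof of Lemma \ref{lLOC}}\label{sAPP}
Let $a\in C^\infty(\bbR^{2|I|})$ have all derivatives bounded by multiples of $1+|x_I|^2$, and suppose that $a$ vanishes within $\epsilon$ of $z$. We claim that
\begin{equation}\label{eAPP}
\Pi\Op(a)g=\negl,
\end{equation}
where each constant is bounded by a seminorm of $a$.

Let $F$ be a polynomial, and let $\#$ denote the Moyal product. Then
\[\norm{\Op(F)\Op(a)g}_{L^2}^2=\int\big(\overline{F\#a}\,\#\,(F\#a)\big)\,W_g,\]
where $W_g$ is the probability density \eqref{eWIG}. By the composition theorem of the Weyl calculus \cite[Chapter 4]{Zw}, the symbol in this integral is polynomially bounded, uniformly in $N$. It is $\negl$ within $\epsilon/2$ of $z$, because every term of its asymptotic expansion vanishes there. By \eqref{ePACK}, the integral of a polynomial against $W_g$ outside this ball is $O(e^{-c'\log^2N})$ for some $c'>0$. Hence $\Op(F)\Op(a)g=\negl$ in $L^2$ for every $F$.

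The Sobolev inequality, which costs only a fixed power of $N$, now gives
\[\sup_q\,(1+|q|)^{|I|+1}|\Op(a)g(q)|=\negl.\]
This implies \eqref{eAPP}.

For (1), expand $f=\sum_na_n(x_I)e_n(x_{I^c})$ in a Fourier series in the other slots. Each $a_n$ vanishes within $\epsilon$ of $z$, and its seminorms decay rapidly in $n$. Therefore
\[\Op_N(f)(\Pi g\otimes\Psi')=\sum_n\Pi\Op(a_n)g\otimes\Op_N(e_n)\Psi'=\negl.\]

For (2), the function $g_t=e^{-it\Op(Q)/\hbar}g$ is a packet with center $\phi_Q^t(z)$, uniformly for $0\leq t\leq1$. The same expansion applied to $H-Q$ gives
\[\big(i\hbar\partial_t-\Op_N(H)\big)(\Pi g_t\otimes\Psi')=\negl.\]
Since $\Op_N(H)$ is Hermitian, Duhamel's formula completes the proof. \qed

\end{document}
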